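\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\bF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Up}{U_{\fp}}
\newcommand{\hotimes}{\widehat\otimes}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

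\title{Coleman theory for Drinfeld modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct analytic families of Drinfeld modular forms of finite slope, in every rank and for every coefficient ring. The weight space is infinite dimensional and its Iwasawa algebra is not Noetherian. We show that the characteristic series of $\Up$ has coefficients in this algebra, and that the eigenvariety exists wherever the eigenvalue of $\Up$ is larger than the H\"older distance from the weight to the integers. We also show that this bound cannot be improved in general.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Coleman theory deforms modular eigenforms of finite slope in families that are analytic in the weight \cite{Co}. These families form the eigencurve of Coleman and Mazur \cite{CM}, which underlies most of the $p$-adic theory of modular forms beyond the ordinary case. Boxer and Pilloni have extended the theory to higher coherent cohomology \cite{BP}.

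For Drinfeld modular forms the ordinary theory is available. Nicole and Rosso developed Hida theory in every rank \cite{NR1}. Barrera Salazar, del Castillo and Rosso developed higher Hida theory for Drinfeld modular curves, and proposed the finite slope theory as a next step \cite{BCR}. In positive slope only \emph{continuous} families are known. Those of \cite{NR1} live over the profinite set $\Z_p$, and those of Hattori \cite{Ha2} concern rank two, under a multiplicity one hypothesis.

There are two obstacles to analytic families. First, the local unit group is not topologically finitely generated, so the Iwasawa algebra is not Noetherian and the eigenvariety machine \cite{Bu} does not apply. Secondly, the locally analytic characters of the $1$-units are just the powers $x\mapsto x^s$ with $s\in\Z_p$ \cite{Je}, so the usual construction of overconvergent forms gives nothing at the other weights. Nicole and Rosso ask for a good Fredholm determinant in this setting. They also ask whether their eigenvalues lie in an extension of the Iwasawa algebra or of a suitable enlargement of it, and whether a Gouv\^ea--Mazur theorem holds in higher rank \cite{NR1,NR2}.

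The goal of this paper is to construct the analytic families, and to find the part of the weight space over which they exist.\\

We now state the results. Let $A$ be the ring of functions regular away from a point on a smooth projective geometrically connected curve over $\bF_q$, of characteristic $p$. Let $\fp$ be a prime of $A$ of norm $Q$, let $\cO=A_\fp$, and let $K$ be its fraction field, with uniformizers of absolute value $Q^{-1}$. We fix a rank $r\geq2$ and a level prime to $\fp$. Write $\mathcal M_k$ for the Drinfeld modular forms of weight $k$ with additional level $K_0(\fp)$, and $\mathcal M_k^\dagger$ for the overconvergent ones. A superscript $\leq h$ denotes the part where $\Up$ has slope at most $h$.

Let $\Lambda=\cO\llbracket\cO^\times\rrbracket$. A \emph{weight} is a continuous character of $\cO^\times$ with values in a complete valued extension of $K$, and an integer $k$ is identified with $\kappa_k(g)=g^k$. If two weights agree on the roots of unity, we define their \emph{H\"older distance} by
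\[
d(\kappa,\kappa')=\sup_{n\geq1}\ \sup_{g\in1+\fp^n}|\kappa(g)-\kappa'(g)|^{1/n}.
\]
Otherwise we put $d(\kappa,\kappa')=1$. A closed ball of radius $\rho<1$ is a polydisc in infinitely many variables, and we write $R_\rho$ for its ring of analytic functions. Finally, let $\delta(\kappa)=\inf_{k\in\Z}d(\kappa,\kappa_k)$. The following statement collects Theorems \ref{thm:series} and \ref{thm:families}, Proposition \ref{prop:classical} and Corollary \ref{cor:coleman}.

\begin{thmA}\leavevmode
\begin{enumerate}
\item There is a unique $D\in\Lambda\llbracket X\rrbracket$ that specializes to $\det(1-X\Up\mid\mathcal M_k^\dagger)$ at every $k\in\Z$. Its specialization $D_\kappa$ at any weight converges for $|X|<\delta(\kappa)^{-1}$.
\item Let $h\geq0$, and let $\kappa_0$ be a weight with $\delta(\kappa_0)<Q^{-h}$, for example any integer. On every small enough ball about $\kappa_0$ there is a finite free $R_\rho$-module $M$ of $\fp$-adic modular forms of the universal weight, stable under $\Up$ and the Hecke operators. On the disc $|X|\leq Q^h$, the series $D$ is a unit times $\det(1-X\Up\mid M)$. At each integer $k$ in the ball, the fibre of $M$ is $\mathcal M_k^{\dagger,\leq h}$. This equals $\mathcal M_k^{\leq h}$ if $k\geq C(1+h)$, where $C$ depends only on $A$, $\fp$, $r$ and the level.
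\item If $\kappa_0$ is an integer, these large integers are Zariski dense in the ball. Every overconvergent eigenform of integer weight and finite slope lies in an analytic family, integral over $R_\rho$, in which classical eigenforms are Zariski dense.
\end{enumerate}
\end{thmA}

Thus the eigenvariety exists over the region $|\Up|>\delta(\kappa)$. Its eigenvalues are integral over $R_\rho$, a completion of $\Lambda\otimes_\cO K$. We also obtain a Gouv\^ea--Mazur theorem in every rank (Corollary \ref{cor:GM}); for rank two see \cite{Ha1,Ha2,Ha4}.

For elliptic modular forms, the characteristic series is entire at every weight. Here the region in Theorem A is the true one (Theorem \ref{thm:optimal}).

\begin{thmB}
For $A=\bF_q[T]$, $\fp=(T)$ and $r=2$, there are a level and an integer $k$ with the following property. For every $\delta\in(0,1)$ with $\log_q\delta$ irrational, there are weights $\kappa$, arbitrarily close to $\kappa_k$ in the supremum norm, such that $\delta(\kappa)=\delta$ and $D_\kappa$ has radius of convergence exactly $\delta^{-1}$.
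\end{thmB}

In particular, $D$ does not converge uniformly on a disc of radius greater than one over any neighbourhood of $\kappa_k$ for the usual topology of the weight space.

Let us describe the tools. We replace overconvergence by a finite order of smoothness. The ring of functions on the Igusa tower is filtered by the weight, like Katz's ring of divided congruences \cite{Ka}. We say that a function has \emph{class $\beta$} if it can be approximated by elements of filtration $n$ with error $o(n^{-\beta})$. We show that the modular sheaf of weight $\kappa$ has a generator of class $\beta$ as soon as $\delta(\kappa)<Q^{-\beta}$. The operator $\Up$ is not compact on forms of class $\beta$, but it is the sum of an operator of finite rank and one of norm arbitrarily close to $Q^{-\beta}$. This is enough for a Riesz theory in slopes less than $\beta$, and that theory needs no Noetherian hypothesis. To prove Theorem B we identify $D$ modulo $\fp$ with a unit root $L$-function. We then compare it with an $L$-function that is a polynomial and satisfies a Ramanujan bound at infinity.

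The principle that logarithmic decay gives analytic continuation to a disc of finite radius is due to Dwork and Sperber \cite{DS}. It was developed for $L$-functions by Wan \cite{Wa1}, Taguchi and Wan \cite{TW}, and Davis and Wan \cite{DW}, who also gave examples where continuation fails. Poles of geometric unit root $L$-functions were found by Liu and Wan \cite{LW}. We apply this principle to the Igusa tower, in families and compatibly with the Hecke action. Our estimate for $\Up$ follows Monsky \cite{Mo}, our Riesz theory adapts Serre's \cite{Se}, and Corollary \ref{cor:GM} follows the method of Wan \cite{Wa2}.

We close with the limits of the results. We treat scalar weights, and we reach top degree cohomology only through duality (Section \ref{ss:duality}). Optimality is proved for the series $D$ in the example above. We do not decide which individual families of positive slope are algebraic over $\Lambda$.

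\section{Drinfeld modular varieties}

\subsection{Preliminaries}
Write $Q=q^d$, and let $\bF\subset\cO$ be the subfield with $Q$ elements. Choose $\varpi\in A$ that is a uniformizer at $\fp$, and put $\val(\varpi)=1$. A bar denotes reduction modulo $\varpi$. The level is an open subgroup $\cK$ of $\prod_{\fq\neq\fp}\mathrm{GL}_r(A_\fq)$.

Let $Y$ be the $\cO$-scheme classifying Drinfeld modules $E$ of rank $r$ with a level $\cK$ structure and a coordinate. Thus $\varphi_a=\sum_{i\leq r\deg a}g_i(a)\tau^i$, with invertible leading coefficient. The scheme $Y$ is affine and smooth of relative dimension $r$ \cite{Dr}. Rescaling the coordinate grades $\cO(Y)$ by the \emph{weight}, and $g_i(a)$ has weight $q^i-1$.

Let $B=\bigoplus_{k\geq0}B_k$ be the integral closure in $\cO(Y)$ of the $\cO$-algebra generated by all the $g_i(a)$. It is normal and finitely generated over $\cO$. We have $\cO(Y)=B[1/\Delta]$, where $\Delta$ is the leading coefficient of $\varphi_\varpi$. The scheme $\operatorname{Proj}B[1/\varpi]$ is the Satake compactification, and $B_k[1/\varpi]$ is the space of modular forms of weight $k$ and level $\cK$ \cite{Pi,BBP}.

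\begin{lem}\label{lem:fibre}
The ring $\overline B$ is reduced and equidimensional of dimension $r$. Its generic points are ordinary points of $Y$.
\end{lem}
\begin{proof}
Since $B$ is normal and $\cO$-flat, $\overline B$ has no embedded primes and is equidimensional of dimension $r$. The locus $\Delta=0$ in $\Spec\overline B$ is finite over the space of homomorphisms $A\to\overline\bF\{\tau\}$ of rank less than $r$, which has dimension at most $r-1$. So the generic points lie in the special fibre of $Y$. This fibre is smooth and its ordinary locus is dense.
\end{proof}

\subsection{The Hasse invariant and overconvergent forms}
The action of $A$ on the formal group $\widehat E$ extends by continuity to $\cO$, with coefficients in the finite $\cO$-modules $B_{q^i-1}$. The change of coordinate
\[
\lambda=-\sum_{\zeta\in\bF^\times}\zeta^{-1}\varphi_\zeta=1+\cdots
\]
makes $\bF$ act linearly. From now on we use this coordinate on $\widehat E$. Homomorphisms of formal $\cO$-modules are then series in $\sigma=\tau^d$, and $\varpi$ acts by
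\[
\sum_{i\geq0}a_i\sigma^i,\qquad a_0=\varpi,\quad a_i\in B_{Q^i-1}.
\]
The form $H=a_1$ lifts the Hasse invariant. By Lemma \ref{lem:fibre}, $(\varpi,H)$ is a regular sequence in $B$, so $B/HB$ is $\cO$-free. We fix homogeneous elements $b_i\in B$, of weights $w_i$, lifting a basis of $B/HB$. Then $B=\bigoplus_i\cO[H]b_i$ and
\begin{equation}\label{eq:count}
\#\{i: w_i\leq n\}=O\big((1+n)^{r-1}\big).
\end{equation}

Let $P_k$ be the weight $k$ part of $B[1/H]$, and let $S=P_0$. The module $P_k$ has the basis
\[
b_{i,k}=b_iH^{(k-w_i)/(Q-1)},\qquad w_i\equiv k\bmod Q-1.
\]
Let $P_{k,n}$ be the span of the $b_{i,k}$ with $w_i\leq n$. Note that $P_{k,k}=B_k$.

The $\varpi$-adic completion $\widehat P_k$ is the module of $\fp$-adic forms of weight $k$. Let $P_k^\dagger$ consist of the sums $\sum c_ib_{i,k}\in\widehat P_k$ such that $\val(c_i)\geq\varepsilon w_i-O(1)$ for some $\varepsilon>0$. Then $\mathcal M_k^\dagger=P_k^\dagger[1/\varpi]$ is the space of overconvergent forms, written in terms of their Katz expansions. The ring $S^\dagger=P_0^\dagger$ is the weak completion of $S$ \cite{MW}, and
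\[
B^\dagger:=\bigoplus_kP_k^\dagger=B[1/H]\otimes_SS^\dagger .
\]
The ring $S^\dagger$ is Noetherian \cite{Fu} and henselian along $\varpi$. Since $S$ is excellent and $S^\dagger\to\widehat S$ is faithfully flat, $S\to S^\dagger$ is regular. Hence $B^\dagger$ is normal.

\subsection{Frobenius, \texorpdfstring{$\Up$}{Up} and Hecke operators}\label{ss:hecke}
The following is the theory of the canonical subgroup, as in \cite{NR1}. We include a proof for our levels.

\begin{prop}\label{prop:FU}\leavevmode
\begin{enumerate}
\item We have $\varphi_\varpi=\nu\pi$ in $B^\dagger\{\tau\}$, with homogeneous coefficients, where $\pi$ is monic and $\overline\pi=\tau^d$. The quotient by $\ker\pi$ is classified by an $\cO$-algebra map $\Phi\colon B\to B^\dagger$ that multiplies weights by $Q$ and satisfies $\Phi(b)\equiv b^Q\bmod\varpi$.
\item Let $\nu_0\equiv H$ be the constant coefficient of $\nu$. Let $F$ be the graded endomorphism of $B^\dagger$ given by $F(b)=\Phi(b)\nu_0^{-k}$ for $b\in B_k$. Then $\Up=\varpi^{1-r}F^{-1}\Tr_F$ preserves each $P_k^\dagger$, and $\Up(F(f)f')=f\,\Up(f')$.
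\end{enumerate}
\end{prop}
\begin{proof}
(1) As a polynomial in the coordinate $z$, we have $\varphi_\varpi\equiv z^Q(H+\cdots)$. Hensel's lemma in the finite $S^\dagger$-algebra $B^\dagger/(H-1)$ gives a unique monic factor congruent to $z^Q$. By uniqueness it is homogeneous for the grading modulo $Q-1$, so it comes from a homogeneous $\pi$ over $B^\dagger$. It cuts out the $\varpi$-torsion of $\widehat E$, which is an $A$-submodule. Hence $\varphi_\varpi=\nu\pi$ and $\pi\varphi_a=\varphi'_a\pi$, with $\nu,\varphi'_a\in B^\dagger\{\tau\}$.

The module $\varphi'$, with the image of the level structure, defines $\Phi\colon\cO(Y)\to B^\dagger[1/\Delta]$. This map reduces to the $Q$-th power map. It sends the $g_i(a)$ into $B^\dagger$, so by normality it sends $B$ into $B^\dagger$.

(2) The map $F$ is injective, and each $P_k^\dagger$ is finite over $F(S^\dagger)$, because both statements hold modulo $\varpi$ (see \cite[\S6]{MW}). So $B^\dagger$ is integral over the normal ring $F(B^\dagger)$. The trace $\Tr_F$ between their total fraction rings therefore maps $P_k^\dagger$ into $F(P_k^\dagger)$.

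By normality, divisibility by $\varpi^{r-1}$ can be checked at the generic points of the special fibre. There $P_k^\dagger$ is generated by an element of $F(P_k^\dagger)$, so we may take $k=0$. Moreover $S$ is smooth there, of relative dimension $r-1$. If $\mu$ is a local generator of the top differential forms, then $F^{-1}\Tr_F(s)\mu$ is the image of $sF^*\mu$ under the trace map on differential forms. As $F$ lifts Frobenius, $F^*\mu$ is divisible by $\varpi^{r-1}$.
\end{proof}

Evaluation at $(E,\ker\pi)$ embeds the finite dimensional space $\mathcal M_k$ of forms of level $\cK\times K_0(\fp)$ in $\mathcal M_k^\dagger$, and its image contains $B_k$. The image is stable under $\Up$. Indeed, the preimages of $E$ under $F$ correspond to the complements of $\ker\pi$ in $E[\fp]$. So $\Up$ is the usual operator, composed with a central operator prime to $\fp$ whose eigenvalues are units.

Let $\fq\neq\fp$ be a prime at which $\cK$ is maximal, and let $1\leq i\leq r$. Let $Y'$ classify points of $Y$ together with a submodule of $E[\fq]$ isomorphic to $(A/\fq)^i$. Let $\iota=1+\cdots$ be the isogeny with this kernel. Its source and target give finite \'etale maps $p_1,p_2\colon Y'\to Y$, and we put $T_{\fq,i}=\Tr_{p_1}p_2^*$.

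Let $B'$ be the integral closure of $p_1^*B$ in $\cO(Y')$. For $a\in\fq\smallsetminus\fp$, the reciprocals of the nonzero roots of $\varphi_a$ are integral over $B$. Hence $\iota$ and the series $\iota^{-1}$ have coefficients in $B'$, and $p_2^*B\subset B'$. These \emph{Hecke operators} act on $B_k$, $P_k^\dagger$ and $\widehat P_k$. They commute with each other, and with $\Up$, since $p_1$ and $p_2$ are \'etale and compatible with $F$.

\section{On the Iwasawa algebra}

Put $G=\cO^\times$ and $G_n=1+\fp^n$, so that $G=\bF^\times\times G_1$. We extend characters of $G_1$ trivially to $\bF^\times$. The algebra $\Lambda$ is a product of $Q-1$ copies of $\Lambda_1=\cO\llbracket G_1\rrbracket$. For a character $\eta$ of $G_1$ with values in a commutative Banach $K$-algebra, put
\[
\|\eta\|=\sup_{n\geq1}\ \sup_{g\in G_n}\|\eta(g)-1\|^{1/n}.
\]
Thus $d(\kappa,\kappa\eta)=\|\eta\|$. If $k\neq k'$ are congruent modulo $Q-1$ and $p^n$ exactly divides $k-k'$, then $d(\kappa_k,\kappa_{k'})=Q^{-p^n}$.

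The group $G_1$ is a product of copies of $\Z_p$. As generators we take $\gamma_i=1+\zeta_i\varpi^{m_i}$, where $m_i$ runs over the positive integers prime to $p$ and $\zeta_i$ over an $\bF_p$-basis of $\bF$. The subgroup $G_n$ is topologically generated by the $\gamma_i^{p^j}$ with $p^jm_i\geq n$. We have $\Lambda_1=\cO\llbracket Z_1,Z_2,\dots\rrbracket$ with $Z_i=[\gamma_i]-1$.

For a complete extension $L$ of $K$ and $0<\rho<1$, let
\[
R_\rho=\Big\{\sum_\alpha c_\alpha Z^\alpha: c_\alpha\in L,\ |c_\alpha|\rho^{|\alpha|}\to0\Big\},\qquad|\alpha|=\sum_i\alpha_im_i.
\]
The norm $\sup|c_\alpha|\rho^{|\alpha|}$ is multiplicative. In characteristic $p$ we have $\eta(g^p)-1=(\eta(g)-1)^p$. So the universal character $\eta^{un}\colon\gamma_i\mapsto1+Z_i$ has $\|\eta^{un}\|=\rho$, and the points of $R_\rho$ are exactly the characters with $\|\eta\|\leq\rho$. For any $L$-valued weight $\kappa_0$, the character $\kappa_0\eta^{un}$ identifies $R_\rho$ with the ring of functions on the ball of radius $\rho$ about $\kappa_0$. We will use the estimate
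\begin{equation}\label{eq:shrink}
\|f-f(0)\|_{\rho'}\leq(\rho'/\rho)\|f\|_\rho\qquad(f\in R_\rho,\ \rho'<\rho).
\end{equation}

The first part of the next proposition is as in \cite[\S7.1]{BCR}. The second does not follow formally, since $R_\rho$ contains unbounded series.

\begin{prop}\label{prop:dense}\leavevmode
\begin{enumerate}
\item An element of $\Lambda_1$ that vanishes at $g\mapsto g^s$ for all positive multiples $s$ of $Q-1$ is zero.
\item Let $L=K$. An element of $R_\rho$ that vanishes at $g\mapsto g^s$ for all sufficiently large multiples $s$ of $Q-1$ in the ball is zero.
\end{enumerate}
\end{prop}
\begin{proof}
(1) An element of $\Lambda_1$ is a measure on $G_1$, and $g\mapsto g^{Q-1}$ is a homeomorphism of $G_1$. By Kaplansky's theorem, polynomials are dense in the continuous functions on a compact subset of $K$. So the functions $g^s$ span a dense subspace.

(2) Let $f=\sum c_\alpha Z^\alpha$, and fix a positive multiple $s$ of $Q-1$. Put
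\[
f_s(z)=\sum_\alpha c_\alpha\prod_i\big((1+\zeta_iz^{m_i})^s-1\big)^{\alpha_i}\in K\llbracket z\rrbracket.
\]
This series converges for $|z|\leq\rho$. Its value at $z=\varpi^{Q^n}$ is the value of $f$ at $g\mapsto g^{sQ^n}$, which is zero for large $n$. Hence $f_s=0$.

Write $c_\alpha=\sum_jc_{\alpha,j}\varpi^j$ with $c_{\alpha,j}\in\bF$. Each coefficient of $f_s$ is a finite $\bF$-linear combination of the $c_\alpha$. So for every $j$, the identity $f_s=0$ remains true in $\bF\llbracket z\rrbracket$ with $c_{\alpha,j}$ in place of $c_\alpha$. Setting $z=\varpi$, we see that $\sum_\alpha c_{\alpha,j}Z^\alpha\in\Lambda_1$ vanishes at $g\mapsto g^s$. This holds for all $s$, so $c_{\alpha,j}=0$ by (1).
\end{proof}

\section{\texorpdfstring{$\fp$}{p}-adic theory}

In this section we measure the smoothness of functions on the Igusa tower. We then trivialize the sheaf of universal weight by a function whose smoothness we control.

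\subsection{The Igusa tower and its filtration}
Let $\mathrm{LT}$ be the formal $\cO$-module on which $\bF$ acts linearly and $\varpi$ acts by $\varpi+\sigma$. Over the $\varpi$-adic completion of $B[1/H]$, the module $\widehat E$ has height one. Hence the isomorphisms $x=\sum x_j\sigma^j\colon\widehat E\to\mathrm{LT}$ form a pro-\'etale $G$-torsor, the \emph{Igusa tower} (compare \cite[\S3.1]{NR1} and \cite[\S6.2]{BCR}). The coefficient $x_0$ is a unit of weight one.

Let $V$ be the ring of functions of weight zero on the tower. Equivalently, it is the ring of functions on the locus $x_0=1$. It is $\cO$-flat and $\varpi$-adically complete. We let $G$ act by $(gf)(x)=f([g]^{-1}x)$, and we view $b\in\widehat P_k$ as the element $b/x_0^k$ of $V$. By descent, $\widehat P_k$ is the $\kappa_k$-eigenspace of $V$.

Put $t_j=x_j/x_0^{Q^j}\in V$ and $t=\sum t_j\sigma^j$, so that $t_0=1$. The relation $(\varpi+\sigma)t=t\sum a_i\sigma^i$ reads
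\begin{equation}\label{eq:igusa}
t_j^Q=\sum_{i=0}^jt_i\,a_{j+1-i}^{Q^i}-\big(\varpi-\varpi^{Q^{j+1}}\big)t_{j+1}\qquad(j\geq0).
\end{equation}
In particular $H=1+(\varpi-\varpi^Q)t_1$. The ring $\overline V$ is free over $\overline B/(H-1)$. A basis is given by the \emph{reduced} monomials $t^\alpha=\prod_{j\geq1}t_j^{\alpha_j}$, those with all $\alpha_j<Q$.

Give $B_w$ degree $w$, and give $t_j$ degree $Q^j$ for $j\geq1$. Let $\Fil^n\subset V$ be the $\cO$-span of the products $bt^\alpha$ of degree at most $n$. For real numbers $n\geq0$ and $C\geq Q$, put
\[
V[n,C]=\Big\{\sum_{j\geq0}\varpi^jf_j: f_j\in\Fil^{n+Cj}\Big\}.
\]
This module is compact, hence closed in $V$. We have $V[n,C]\,V[n',C]\subset V[n+n',C]$ and $\varpi V[n+C,C]\subset V[n,C]$. Also
\begin{equation}\label{eq:H}
H^m\in1+\varpi V[Q,Q]\subset V[0,Q]\qquad(m\in\Z).
\end{equation}

\begin{lem}\label{lem:basis}
Choose arbitrary integers $n_i$, and give $b_iH^{n_i}t^\alpha$ the degree $w_i+\deg t^\alpha$. For $t^\alpha$ reduced, these elements form an orthonormal basis of $V$. An element of $V$ lies in $V[n,C]$ if and only if its coefficient at each basis vector of degree $n'$ has valuation at least $(n'-n)/C$.
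\end{lem}
\begin{proof}
The elements reduce to a basis of $\overline V$. A basis vector of degree $n'$ lies in $V[n',Q]$ by \eqref{eq:H}, so the condition is sufficient.

Conversely, substituting \eqref{eq:igusa} for $t_j^Q$ lowers the number of factors $t_i$ and does not raise the degree. So $\Fil^n$ is spanned by elements $b_iH^mt^\alpha$ with $t^\alpha$ reduced and $w_i+\deg t^\alpha\leq n$. Let $W_n$ be the span of the basis vectors of degree at most $n$. By \eqref{eq:H}, $\Fil^n\subset W_n+\varpi V[n+Q,Q]$. Therefore $V[n,C]\subset W_n+\varpi V[n+C,C]$, and we iterate.
\end{proof}

For a given $k$, we can choose the $n_i$ so that the basis contains all the $b_{i,k}$. We also deduce
\begin{equation}\label{eq:divide}
V[n,C]\cap\varpi V=\varpi V[n+C,C]\subset V[0,n+C].
\end{equation}
Each element of $P_k^\dagger$ lies in $V[C,C]$ for some $C$.

\subsection{Estimates for the operators}
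We extend $F$ and the Hecke operators to $V$. Write $\lambda\nu\Phi(\lambda)^{-1}=\sum\nu_i\sigma^i$. This is the isomorphism from the formal group of $E/\ker\pi$ to $\widehat E$ induced by $\nu$, and $\nu_i$ has weight $Q^{i+1}-1$. Sending $(E,x)$ to $(E/\ker\pi,x\sum\nu_i\sigma^i)$ defines a ring endomorphism $F$ of $V$. It commutes with $G$, reduces to the $Q$-th power map, and restricts to the previous $F$ on each $P_k^\dagger$. Explicitly,
\begin{equation}\label{eq:Ft}
F(t_j)=\nu_0^{-Q^j}\sum_{i\leq j}t_i\,\nu_{j-i}^{Q^i}.
\end{equation}
Similarly, transporting $x$ along $\iota$ defines $p_2^*\colon V\to V\hotimes_BB'$. Composing with the trace $B'\to B$ gives $T_{\fq,i}$ on $V$, commuting with $G$.

\begin{prop}\label{prop:estimates}
The Hecke operators preserve each $\Fil^n$. There is a constant $C_0\geq Q^2$ such that, for all $n$ and all $k$,
\[
F(V[n,Q])\subset V[Qn,C_0],\qquad\Up\big(\widehat P_k\cap V[n,C_0]\big)\subset V[n/Q+C_0,C_0].
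\]
\end{prop}
\begin{proof}
In the linearized coordinates, $\iota^{-1}=\sum c_j\sigma^j$ with $c_j\in B'$ of weight $Q^j-1$. Then $p_2^*t_j=\sum_{i\leq j}t_ic_{j-i}^{Q^i}$ has degree at most $Q^j$. Since $p_2^*\colon B\to B'$ and the trace preserve weights, the first claim follows.

Let $b$ be one of finitely many homogeneous generators of $B$, of weight $w$. Then $\Phi(b)\in b^Q+\varpi P_{Qw}^\dagger\subset V[Qw,C]$ for large $C$. Hence $\Phi(B_w)\subset V[Qw,C]$ for all $w$. The finitely many coefficients of $\nu$ are congruent to elements of $B$, so we may also assume that $\nu_i\in V[Q^{i+1}-1,C]$ for all $i$. Since $\nu_0\in1+\varpi V[C,C]$ for large $C$, we have $\nu_0^{-1}\in V[0,C]$. Now \eqref{eq:Ft} gives $F(\Fil^n)\subset V[Qn,C]$. The estimate for $F$ follows for every $C_0\geq\max(C,Q^2)$.

For $\Up$, suppose first that $0\leq k\leq Q-2$. The module $\bigoplus_{w\equiv k}\overline B_w$ is finite over the $Q$-th powers of $\bigoplus_{w\equiv0}\overline B_w$, where the congruences are modulo $Q-1$. Homogeneous generators give finitely many $f_i\in P_{k,n_i}$ with the following property: each $f\in P_{k,n}$ is congruent modulo $\varpi$ to a sum $\sum F(s_i)f_i$ with $s_i\in P_{0,(n-n_i)/Q}$. Here $s_i=0$ if $n_i>n$. By \eqref{eq:divide} and Lemma \ref{lem:basis},
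\[
\widehat P_k\cap V[n,C_0]\subset\sum_iF(P_{0,n/Q})f_i+\varpi\big(\widehat P_k\cap V[n+C_0,C_0]\big).
\]
Iterating, each element on the left is a sum $\sum F(s_i)f_i$ with $s_i\in\widehat S\cap V[n/Q,C_0]$. Its image under $\Up$ is $\sum s_i\Up(f_i)$. It suffices to take $C_0$ so large that all the overconvergent forms $\Up(f_i)$ lie in $V[C_0,C_0]$.

The other weights follow from the identity $\Up(H^mf)=H^m\Up\big(H^mF(H^{-m})f\big)$, since $H^{\pm m}$ and $F(H^{-m})$ lie in $V[0,C_0]$.
\end{proof}

Write $\Up b_{j,k}=\sum_iu_{ij}b_{i,k}$. We obtain, uniformly in $k$,
\begin{equation}\label{eq:matrix}
\val(u_{ij})\geq\max\Big(0,\ \frac{w_i-w_j/Q}{C_0}-1\Big).
\end{equation}
For $0<\varepsilon\leq1/C_0$, it follows that $\Up$ is compact on the Banach space with orthogonal basis $(b_{i,k})$ and $\|b_{i,k}\|=Q^{\varepsilon w_i}$. The union of these spaces is $\mathcal M_k^\dagger$. Their common Fredholm determinant is $\det(1-X\Up\mid\mathcal M_k^\dagger)$.

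\subsection{Forms of class \texorpdfstring{$\beta$}{beta}}
Let $R$ be a commutative Banach $K$-algebra, and let $(v_\mu)$ be a basis as in Lemma \ref{lem:basis}.

\begin{defi}
For $\beta\geq0$, let $V_R^\beta$ be the space of sums $f=\sum c_\mu v_\mu$ with $c_\mu\in R$ and $\|c_\mu\|(1+\deg v_\mu)^\beta\to0$. We give it the norm
\[
\|f\|_\beta=\sup_\mu\|c_\mu\|(1+\deg v_\mu)^\beta .
\]
We define $P_{k,R}^\beta$ in the same way with the basis $(b_{i,k})$.
\end{defi}

By Lemma \ref{lem:basis}, an element $f\in V[n,C]$ lies in $V_R^\beta$, and
\begin{equation}\label{eq:norm}
\|f\|_\beta\leq\sup_{j\geq0}Q^{-j}(1+n+Cj)^\beta\leq c_\beta(1+n+C)^\beta,
\end{equation}
where $c_\beta$ depends only on $\beta$ and $Q$. The supremum equals $(1+n)^\beta$ once $n$ is large in terms of $C$ and $\beta$. In particular, another choice of basis gives the same space with an equivalent norm.

\begin{prop}\label{prop:algebra}
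The space $V_R^\beta$ is a ring with bounded multiplication, on which $F$ and the Hecke operators are bounded. Its $\kappa_k$-eigenspace is $P_{k,R}^\beta$. If $y\in V_R^\beta$ and $\|y\|_0<1$, then $1-y$ is a unit of $V_R^\beta$.
\end{prop}
\begin{proof}
A product of $N$ basis vectors of degree at most $n$ lies in $V[Nn,Q]$. By \eqref{eq:norm}, multiplication is bounded and
\[
\|y^N\|_\beta\leq cN^\beta\|y\|_\beta\|y\|_0^{N-1}
\]
with $c$ independent of $N$. So $\sum y^N$ converges. The claims on $F$ and the Hecke operators follow from Proposition \ref{prop:estimates} and \eqref{eq:norm}.

As $K$ is discretely valued, $R$ has an orthonormal basis for an equivalent norm. So the $\kappa_k$-eigenspace of $V\hotimes R$ is $\widehat P_k\hotimes R$. We conclude by using a basis that contains the $b_{i,k}$.
\end{proof}

\subsection{Universal weights}
The next proposition is the key step. The H\"older exponent of a character becomes the class of its eigenfunction.

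\begin{prop}\label{prop:e}
There is $e\in V\llbracket G_1\rrbracket$, of augmentation $1$ and fixed by $\bF^\times$, such that $g(e)=[g]e$ for all $g\in G_1$, with the following property. If $\eta\colon G_1\to R^\times$ satisfies $Q^\beta\|\eta\|<1$, then the specialization $e_\eta$ is a unit of $V_R^\beta$, and $\|e_\eta-1\|_0\leq\|\eta\|$.
\end{prop}
\begin{proof}
We first replace the $t_j$ by functions on which $G$ acts through finite quotients. Put $\tilde a_i=a_iH^{-(Q^i-1)/(Q-1)}\in S$, so that $\tilde a_1=1$. By \eqref{eq:igusa} and Hensel's lemma, there is a unique series $s=\sum s_j\sigma^j$ over $V$ with $s_0=1$, $s\equiv t\bmod\varpi$ and $\sigma s=s\sum_{i\geq1}\tilde a_i\sigma^i$. The last condition means
\[
s_j^Q-s_j=\sum_{i<j}s_i\,\tilde a_{j+1-i}^{Q^i}.
\]
The group $G$ fixes the $\tilde a_i$, and $\bF^\times$ fixes $t$. If $g\in G_1$ and $g^{-1}=\sum c_n\varpi^n$ with $c_n\in\bF$, then $g(t)\equiv(\sum c_n\sigma^n)t$. By uniqueness, $\bF^\times$ fixes $s$ and
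\begin{equation}\label{eq:action}
g(s)=\Big(\sum c_n\sigma^n\Big)s.
\end{equation}

We claim that $s_j\in V[Q^j,Q^{j+2}]$. By induction on $j$, the element
\[
y_j=\sum_{i<j}s_i\,\tilde a_{j+1-i}^{Q^i}-(t_j^Q-t_j)
\]
lies in $V[Q^{j+1},Q^{j+1}]\cap\varpi V$. By \eqref{eq:divide} it lies in the closed ring $V[0,Q^{j+2}]$. Since $s_j=t_j-\sum_{l\geq0}y_j^{Q^l}$, the claim follows.

Put $\theta_0=1$ and $\theta_n=\prod_{j=1}^n(-s_j^{Q-1})$. By \eqref{eq:action}, $G_n$ fixes $s_1,\dots,s_{n-1}$, and $G_n/G_{n+1}\cong\bF$ acts on $s_n$ by translations. Since $\sum_{c\in\bF}(s_n+c)^{Q-1}=-1$, we get
\begin{equation}\label{eq:theta}
\sum_{g\in G_n/G_{n+1}}g(\theta_n)=\theta_{n-1}.
\end{equation}
So the elements $\sum_{g\in G_1/G_{n+1}}g(\theta_n)[g]^{-1}$ of $V[G_1/G_{n+1}]$ are compatible. They define $e$, which has the stated augmentation and equivariance.

By the claim and \eqref{eq:action}, we have $g(\theta_n)\in V[Q^{n+1},Q^{n+2}]$ for all $g\in G_1$. Hence $\|g(\theta_n)\|_\beta\leq cQ^{n\beta}$, with $c$ independent of $n$ and $g$. Choose representatives $\Gamma_n$ for $G_1/G_{n+1}$, with $\Gamma_0=\{1\}$. For $g\in\Gamma_n$, let $g^-\in\Gamma_{n-1}$ represent $gG_n$. By \eqref{eq:theta},
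\[
e_\eta=1+\sum_{n\geq1}\ \sum_{g\in\Gamma_n}\big(\eta(g)^{-1}-\eta(g^-)^{-1}\big)g(\theta_n).
\]
The $n$-th term has $0$-norm at most $\|\eta\|^n$ and $\beta$-norm at most $c(Q^\beta\|\eta\|)^n$. So $e_\eta\in V_R^\beta$, and it is a unit by Proposition \ref{prop:algebra}.
\end{proof}

\section{Coleman theory}

\subsection{The characteristic series}
Fix an integer $k$ and a character $\eta\colon G_1\to R^\times$ with $Q^\beta\|\eta\|<1$, and put $\kappa=\kappa_k\eta$. Let $V_\kappa^\beta$ be the $\kappa$-eigenspace of $V_R^\beta$. This is our space of \emph{forms of weight $\kappa$ and class $\beta$}. By Propositions \ref{prop:algebra} and \ref{prop:e}, it is stable under the Hecke operators and
\[
V_\kappa^\beta=e_\eta P_{k,R}^\beta,\qquad\xi_\eta:=e_\eta/F(e_\eta)\in P_{0,R}^\beta,\qquad\|\xi_\eta\|_0\leq1.
\]
We define
\[
\Up(e_\eta f)=e_\eta\Up(\xi_\eta f).
\]
By Proposition \ref{prop:FU}(2), this does not depend on $k$ or on the generator $e_\eta$. At integer weights it is the previous operator.

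The same formula defines $\Up$ on the universal module $e(\widehat P_k\hotimes\Lambda_1)$, with $\xi=e/F(e)\in\widehat S\hotimes\Lambda_1$. On this module $\Up$ and the Hecke operators commute, by Proposition \ref{prop:dense}(1), because they commute at integer weights. Hence they commute in every weight.

\begin{prop}\label{prop:essential}
The operator $f\mapsto\Up(\xi_\eta f)$ is bounded on $P_{k,R}^\beta$, and
\[
\limsup_{j\to\infty}\frac{\|\Up(\xi_\eta b_{j,k})\|_\beta}{\|b_{j,k}\|_\beta}\leq Q^{-\beta}.
\]
\end{prop}
\begin{proof}
Write $\xi_\eta=\sum c_ib_{i,0}$. By Proposition \ref{prop:estimates}, $\Up(b_{i,0}b_{j,k})$ lies in $V[(w_i+w_j)/Q+C_0,C_0]$. This gives boundedness. For large $w_j$, \eqref{eq:norm} bounds the ratio by
\[
\sup_i\|c_i\|\Big(\frac{1+C_0+(w_i+w_j)/Q}{1+w_j}\Big)^\beta.
\]
The terms with $w_i\leq\sqrt{w_j}$ are at most $Q^{-\beta}+o(1)$, because $\|c_i\|\leq1$. The others are at most $\|c_i\|(1+w_i)^\beta$ for large $w_j$, and this tends to zero.
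\end{proof}

\begin{thm}\label{thm:series}
There is a unique $D\in\Lambda\llbracket X\rrbracket$ with $D_{\kappa_k}=\det(1-X\Up\mid\mathcal M_k^\dagger)$ for all $k\in\Z$. Its coefficients tend to zero in $\Lambda$. For every weight $\kappa$, the series $D_\kappa$ converges for $|X|<\delta(\kappa)^{-1}$.
\end{thm}
\begin{proof}
Uniqueness follows from Proposition \ref{prop:dense}(1). Fix $k$, and identify the corresponding factor of $\Lambda$ with $\Lambda_1$ by means of the universal character times $\kappa_k$. Let $D^{(n)}$ be the determinant $\det(1-X\,\cdot\,)$ of the matrix of $\Up\circ\xi$, truncated to the $b_{i,k}$ with $w_i\leq n$.

Modulo an open ideal $I$, the element $\xi$ has bounded degree and $\varpi$ is nilpotent. So there is a constant $c_I$ such that $\Up\circ\xi$ maps $P_{k,n}$ into $P_{k,n/Q+c_I}$ modulo $I$. Thus for large $n$ it preserves $P_{k,n}$ and is zero on $P_{k,n+1}/P_{k,n}$. It follows that $D^{(n)}$ modulo $I$ is eventually a constant polynomial. We put $D=\lim D^{(n)}$.

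At an integer weight $k'=k+(Q-1)m$ we have $e_\eta=yH^m$ with $y\in\widehat S^\times$. So the matrix of $\Up\circ\xi_\eta$ is conjugate, by multiplication by $y$, to the matrix of $\Up$ in the basis $(b_{i,k'})$. Modulo $\varpi^N$, both $y$ and $y^{-1}$ raise degrees by a bounded amount, say $c$. For large $n$, apply the identity $\det(1-X\mathsf{AB})=\det(1-X\mathsf{BA})$ to
\[
\mathsf A=y\colon P_{k,n}\to P_{k,n+c},\qquad\mathsf B=\Up\xi_\eta y^{-1}\colon P_{k,n+c}\to P_{k,n}.
\]
This shows that $D_{\kappa_{k'}}\equiv\det(1-X\Up\mid\mathcal M_{k'}^\dagger)\bmod\varpi^N$ for every $N$. By uniqueness, $D$ does not depend on the choice of $k$ in its class.

Finally, let $\delta(\kappa)<Q^{-\beta}$, and choose $k$ with $Q^\beta\|\kappa/\kappa_k\|<1$. A principal minor is bounded by the product of the ratios in Proposition \ref{prop:essential} over its columns. So $D_\kappa$ converges for $|X|<Q^\beta$.
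\end{proof}

\subsection{Slope decompositions}

\begin{thm}\label{thm:families}
Let $\kappa_0$ be an $L$-valued weight, and let $0\leq h<\beta$ satisfy $\delta(\kappa_0)<Q^{-\beta}$. For $\rho$ small enough, put $R=R_\rho$ and $\kappa=\kappa_0\eta^{un}$. There is a decomposition $V_\kappa^\beta=M\oplus M'$, stable under $\Up$ and the Hecke operators, such that:
\begin{enumerate}
\item $M$ is finite free over $R$, and $D_\kappa$ is a unit times $\det(1-X\Up\mid M)$ on the disc $|X|\leq Q^h$.
\item At every point of the ball, the slopes of $\Up$ on $M$ are at most $h$ and do not depend on the point. The spectral radius of $\Up$ on $M'$ is less than $Q^{-h}$.
\item The fibre of $M$ at an integer $k$ in the ball is $\mathcal M_k^{\dagger,\leq h}\otimes_KL$.
\end{enumerate}
The same statements hold for the single weight $\kappa_0$, with $R=L$.
\end{thm}
\begin{proof}
Choose an integer $k_0$ with $d(\kappa_0,\kappa_{k_0})<Q^{-\beta}$, and take $\rho<Q^{-\beta}$. We identify $V_\kappa^\beta$ with $W=P_{k_0,R}^\beta$, and write $U$ for the operator corresponding to $\Up$. Choose $\vartheta$ with $Q^{-\beta}<\vartheta<Q^{-h}$ such that $D_{\kappa_0}$ has no zero with $Q^h<|X|\leq\vartheta^{-1}$. Let $\cT$ be the Banach ring of series over $R$ that converge for $|X|\leq\vartheta^{-1}$.

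\emph{Step 1: the resolvent.} By Proposition \ref{prop:essential}, we can write $U=U_0+U_1$ with $\|U_1\|<\vartheta$. Here $U_0$ is $U$ composed with the projection on the span $W_0$ of finitely many basis vectors. Over $\cT$, the operator $1-XU_1$ is invertible and
\[
1-XU=(1-XU_1)\big(1-X(1-XU_1)^{-1}U_0\big).
\]
The last factor is block triangular. Its diagonal blocks are a finite matrix $\mathsf A(X)$ on $W_0$ and the identity.

The same factorization holds for the truncations of $U$. The truncated matrices $\mathsf A$ converge coefficientwise to $\mathsf A$, because the truncations are uniformly bounded and converge on each vector. In the truncated determinants of $1-XU_1$, the coefficient of $X^j$ has norm at most $\|U_1\|^j$. Passing to the limit, $D_\kappa$ is a unit of $\cT$ times $\det\mathsf A$. We conclude that:
\begin{enumerate}
\item[(a)] the cokernel of $1-XU$ on $W\hotimes\cT$ is finitely presented, with Fitting ideal $(D_\kappa)$;
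\item[(b)] the operator valued series $D_\kappa(X)\sum X^nU^n$ converges for $|X|\leq\vartheta^{-1}$.
\end{enumerate}

\emph{Step 2: the projector.} On the circle $|X|=\vartheta^{-1}$, one term of $D_{\kappa_0}$ is strictly dominant, say that of degree $n_0$. By \eqref{eq:shrink}, after shrinking $\rho$ we have $\|D_\kappa-D_{\kappa_0}\|_\cT<1$. Then the part of the Newton polygon that describes the zeros with $|X|\leq\vartheta^{-1}$ is the same at all points of the ball.

By Weierstrass preparation, $D_\kappa$ is a unit times a polynomial $P\in R[X]$ of degree $n_0$ with $P(0)=1$. The leading coefficient of $P$ is a unit, and the leading term is strictly dominant on the circle. Put $P^*(Z)=Z^{n_0}P(1/Z)$. Then $1/P^*=\sum c_nZ^n$ converges for $|Z|\leq\vartheta$. By (b), we have $\|U^nP^*(U)\|=o(\vartheta^n)$. So the series
\[
\Pi'=\sum_{n\geq0}c_nU^nP^*(U)
\]
converges. The identity $P^*\sum c_nZ^n=1$ gives $\Pi'P^*(U)=P^*(U)$, and therefore $\Pi'^2=\Pi'$.

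Put $\Pi=1-\Pi'$, $M=\Pi W=\ker P^*(U)$ and $M'=\Pi'W$. As $\Pi$ is a limit of polynomials in $U$, both summands are stable under the Hecke operators. Moreover $\|U^n\Pi'\|=o(\vartheta^n)$. So the spectral radius on $M'$ is at most $\vartheta$, and $1-XU$ is invertible on $M'\hotimes\cT$. The cokernel in (a) is therefore the cokernel of $1-XU$ on $M\hotimes\cT$.

\emph{Step 3: freeness.} At the centre of the ball, the cokernel in (a) is finite dimensional over $L$. It surjects onto the fibre $M_0$ of $M$ by the substitution $X=U^{-1}$. So $M_0$ is finite dimensional.

Let $\Pi_0$ be the value of $\Pi$ at the centre. By \eqref{eq:shrink}, shrinking $\rho$ makes $\|\Pi-\Pi_0\|$ as small as we like. Then $\Pi\Pi_0+(1-\Pi)(1-\Pi_0)$ is close to $1$, hence invertible, and it conjugates $\Pi_0$ to $\Pi$. So $M\cong M_0\otimes_LR$ is finite free. Comparing Fitting ideals proves (1), and (2) follows from Step 2.

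For (3), the fibre of $V_\kappa^\beta$ at $k$ is $P_{k,L}^\beta$, which contains $\mathcal M_k^\dagger$. By (2), the fibre of $M$ contains $\mathcal M_k^{\dagger,\leq h}$. The two have the same dimension, by (1), Theorem \ref{thm:series} and the Riesz theory of compact operators \cite{Se}.
\end{proof}

\subsection{Classicality}
For eigenforms, \cite{NR1} proves classicality under the sharper condition $k>h+r-1$. We need the whole slope space, and we give a direct argument.

\begin{prop}\label{prop:classical}
If $k\geq2C_0(1+h)$, then $\mathcal M_k^{\leq h}=\mathcal M_k^{\dagger,\leq h}$.
\end{prop}
\begin{proof}
Take $\beta>h$, and let $\Pi\colon P_{k,K}^\beta\to\mathcal M_k^{\dagger,\leq h}$ be the projector. It is a limit of polynomials in $\Up$, so it maps $\mathcal M_k$ onto $\mathcal M_k^{\leq h}$.

Suppose that the two slope spaces differ. After a finite extension of $K$, their quotient has a nonzero linear form that is an eigenvector for $\Up$, with eigenvalue $a$ of valuation at most $h$. Composing with $\Pi$ gives a bounded linear form $\ell\neq0$ on $P_{k,K}^\beta$, with $\ell\circ\Up=a\ell$, that vanishes on $B_k=P_{k,k}$.

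Since $|\ell(b_{i,k})|=O\big((1+w_i)^\beta\big)$, the quantity $|\ell(b_{i,k})|Q^{-w_i/C_0}$ attains its maximum at some index $j$. Necessarily $w_j>k$. By \eqref{eq:matrix},
\[
|a|\,|\ell(b_{j,k})|\leq\sup_i|u_{ij}|\,|\ell(b_{i,k})|\leq Q^{1+w_j/(QC_0)-w_j/C_0}\,|\ell(b_{j,k})|.
\]
Hence $h\geq w_j/(2C_0)-1>k/(2C_0)-1$, a contradiction.
\end{proof}

\begin{cor}\label{cor:GM}
There is a constant $C$ with the following property. Suppose that $k,k'\geq C(1+h)$, that $k\equiv k'\bmod(Q-1)p^n$, and that $p^n>C(1+h)^r$. Then $\Up$ has the same slopes at most $h$ on $\mathcal M_k$ and on $\mathcal M_{k'}$, with the same multiplicities.
\end{cor}
\begin{proof}
For the norm $\|b_{i,k}\|=Q^{w_i/C_0}$, the $j$-th column of $\Up$ has relative norm at most $Q^{1-w_j/(2C_0)}$. By \eqref{eq:count}, the coefficient of $X^m$ in $D_{\kappa_k}$ has valuation at least $c\,m^{r/(r-1)}-c'm$, with $c>0$ and $c'$ independent of $k$. So the points of the Newton diagram on or below the line of slope $h$ through the origin have height $O\big((1+h)^r\big)$. These points determine the slopes at most $h$. By Theorem \ref{thm:series}, $D_{\kappa_k}\equiv D_{\kappa_{k'}}\bmod\varpi^{p^n}$, so the points are the same for $k$ and $k'$. We conclude by Proposition \ref{prop:classical}.
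\end{proof}

\subsection{The eigenvariety}
Let $\mathcal H$ be the polynomial $\cO$-algebra on $\Up$ and the $T_{\fq,i}$. The \emph{eigenvariety} consists of the pairs $(\kappa,\chi)$, where $\chi$ is a system of eigenvalues of $\mathcal H$ that occurs in $V_\kappa^\beta$ and
\[
\delta(\kappa)<Q^{-\beta}<|\chi(\Up)|.
\]
The spaces $V_\kappa^\beta$ decrease as $\beta$ grows. By Theorem \ref{thm:families}(1), the dimension of their part of slope at most $h<\beta$ does not depend on $\beta$. So this part itself does not depend on $\beta$.

With $M$ as in Theorem \ref{thm:families}, let $\mathbb T\subset\End_R(M)$ be the $R$-algebra generated by $\mathcal H$. By the Cayley--Hamilton theorem, $\mathbb T$ is integral over $R$, and the map from a fibre of $\mathbb T$ to the endomorphisms of the fibre of $M$ has nil kernel. Hence the points of $\mathbb T$ are exactly the points of the eigenvariety of slope at most $h$ above the ball. Two balls are either disjoint or nested, and the projectors are compatible with base change. So these charts are compatible, and they cover the eigenvariety.

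\begin{cor}\label{cor:coleman}
Let $f\in\mathcal M_{k_0}^\dagger\otimes_K\overline K$ be an eigenform of finite slope $h$. There are a ball about $k_0$ with ring $R$, a domain $\mathbb I\supset R$ that is integral and generically finite over $R$, and a homomorphism $\mathcal H\to\mathbb I$, such that:
\begin{enumerate}
\item the eigenvalues of $f$ are obtained at a point of $\mathbb I$ above $k_0$;
\item every integer $k$ in the ball lifts to a point of $\mathbb I$, and every such point gives the eigenvalues of an overconvergent eigenform of weight $k$ and slope $h$, which is classical if $k\geq2C_0(1+h)$;
\item these classical points are Zariski dense in $\Spec\mathbb I$.
\end{enumerate}
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:families} with $L=K$. If slopes smaller than $h$ occur, apply it also to the largest of them, and replace $M$ by the complement of the resulting summand. Then $M$ is finite projective and has only the slope $h$.

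Let $\mathbb I$ be the quotient of $\mathbb T$ by a minimal prime contained in the prime of $f$. A minimal prime consists of zero divisors, and $\mathbb T$ is torsion free over the domain $R$. So $R$ injects into $\mathbb I$. Parts (1) and (2) follow from lying over, Theorem \ref{thm:families} and Proposition \ref{prop:classical}.

A nonzero element of $\mathbb I$ divides a nonzero element of $R$, namely the constant term of an integral equation of least degree. If the former vanished at all classical points, the latter would vanish at all large integers in the ball. This contradicts Proposition \ref{prop:dense}(2).
\end{proof}

\begin{rmk}
One also gets families in a single variable. Let $s$ be a positive multiple of $Q-1$, and write $g\in G_1$ as a power series $g(\varpi)$ over $\bF$. The weights $g\mapsto g^{k_0}g(z)^s$, for $|z|\leq\rho$, form an analytic disc in the ball. So for $T\in\mathcal H$, the characteristic polynomials of $T$ on $\mathcal M_{k_0+sQ^n}^{\leq h}$, for large $n$, are the values at $z=\varpi^{Q^n}$ of one polynomial with coefficients analytic in $z$.
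\end{rmk}

\subsection{Duality for families}\label{ss:duality}
The theory in top degree is now a formal consequence. Assume that $\cK$ is small enough for the sheaf $\omega$ of weight one forms to be invertible on the Satake compactification $\overline Y_0(\fp)$ over $K$. This scheme is normal and projective of dimension $r-1$. Let $\omega^\circ$ be its dualizing sheaf. Serre duality in top degree gives
\[
\operatorname H^{r-1}\big(\overline Y_0(\fp),\omega^\circ\otimes\omega^{-k}\big)^*=\Hom(\omega^\circ,\omega^\circ\otimes\omega^k)=\mathcal M_k .
\]
We let $\mathcal H$ act on this cohomology group by transposition. Let $M$ be as in Theorem \ref{thm:families}, on a ball about an integer, and put $N=\Hom_R(M,R)$. For the integers $k\geq2C_0(1+h)$ in the ball, we obtain $\mathcal H$-equivariant isomorphisms
\[
M\otimes_{R,k}K\cong\operatorname H^0\big(\overline Y_0(\fp),\omega^k\big)^{\leq h},\qquad
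N\otimes_{R,k}K\cong\operatorname H^{r-1}\big(\overline Y_0(\fp),\omega^\circ\otimes\omega^{-k}\big)^{\leq h}.
\]
The perfect pairing $M\times N\to R$ specializes to Serre duality. This is the finite slope counterpart of the interpolation theorem of \cite{BCR}.

\section{On the radius of convergence}

In this section we prove Theorem B. We take $A=\bF_q[\varpi]$, $\fp=(\varpi)$ and $r=2$, and we let $\cK$ be the subgroup where $\det\equiv1\bmod(\varpi-1)$.

Write $\varphi_\varpi=\varpi+H\tau+\Delta\tau^2$. If $(\lambda_1,\lambda_2)$ is a basis of $E[\varpi-1]$, then $y=(\lambda_1\lambda_2^q-\lambda_1^q\lambda_2)^{-1}$ transforms by the inverse of the determinant and satisfies $\Delta=(\varpi-1)y^{q-1}$. Hence $B=\cO[H,y]$, where $y$ has weight $q+1$. Put $u=\Delta/H^{q+1}$. In $\overline V$ we have $u=-y^{q-1}$ and
\[
\overline P_k=\bigoplus_ly^l\,\bF_q[u],\qquad0\leq l\leq q-2,\quad2l\equiv k\bmod q-1.
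\]

\subsection{The operator \texorpdfstring{$\Up$}{Up} on the special fibre}
Let $\mathcal C$ be the Cartier operator on $\bF_q[u]$. It sends $u^{qn+q-1}$ to $u^n$ and the other monomials to zero.

\begin{lem}\label{lem:cartier}
For $f\in\bF_q[u]$, we have $\Up(y^lf)=y^l\,\mathcal C\big((-u)^{q-l}f\big)$ in $\overline V$.
\end{lem}
\begin{proof}
Write $\varphi_\varpi=(\nu_0+\Delta\tau)(\pi_0+\tau)$. Then $\nu_0\pi_0=\varpi$ and $\nu_0+\Delta\pi_0^q=H$. The quotient module is obtained by exchanging the two factors. So $\Phi(\Delta)=\Delta^q$ and
\[
\Phi(H)=\nu_0^q+\pi_0\Delta\equiv H^q(1+\varpi u)\bmod\varpi^2 .
\]
Thus $F(u)\equiv u^q(1-\varpi u)$. Modulo $\varpi^2$, the minimal polynomial of $u$ over $\cO\langle F(u)\rangle$ is therefore $Z^q-\varpi F(u)Z-F(u)$. By Newton's identities, $\Up(u^j)\equiv0$ for $0\leq j<q-1$, and $\Up(u^{q-1})\equiv-u$, modulo $\varpi$. Hence $\Up(f)=\mathcal C((-u)^qf)$. This computation in level one is valid in level $\cK$, because the change of level is generically \'etale on the special fibre.

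In $\overline V$ we have $F(-u)=(-u)^q$ and $F(y^l)=(-u)^ly^l$. So
\[
-u\,\Up(y^lf)=\Up\big(F(y^l)(-u)^{q-l}f\big)=y^l\,\mathcal C\big((-u)^{2q-l}f\big)=-u\,y^l\,\mathcal C\big((-u)^{q-l}f\big).\qedhere
\]
\end{proof}

We use Anderson's trace formula \cite{An} (see also \cite{TW}) in the following form. Let $\Theta(u)$ be a square matrix of polynomials with coefficients in a commutative $\bF_q$-algebra. For large $N$, the operator $\mathcal C\circ\Theta$ preserves the vectors of polynomials of degree at most $N$. On these vectors,
\begin{equation}\label{eq:trace}
\det(1-X\,\mathcal C\circ\Theta)=\prod_x\det\big(1-X^{m}\Theta_x\big)^{-1},\qquad\Theta_x=\Theta(x^{q^{m-1}})\cdots\Theta(x^q)\Theta(x).
\end{equation}
Here $x$ runs over the closed points of the affine line over $\bF_q$, and $m=\deg x$. This is a universal identity in the coefficients of $\Theta$. In particular, the Euler product is a polynomial.

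Let $x\neq0$ be a closed point of degree $m$, and let $\psi_x\in\bF_q^\times$ be the norm of $-x$. The Frobenius $\tau^m$ of the Drinfeld module $\varphi_\varpi=\tau+x\tau^2$ acts on its formal group by some $\beta_x\in\cO$. Let $t$ be a point of the Igusa tower above $x$, with $t_0=1$. Then $t\tau^m=[\beta_x]t$ and $\tau^mt=[\varpi^m]t$. So the $q^m$-Frobenius sends $t$ to $[\alpha_x]t$, where $\alpha_x=\varpi^m/\beta_x\in G_1$. The product of the values of $\overline\xi$ at the conjugates of $x$ telescopes to $\overline e(t)/\overline e([\alpha_x]t)=[\alpha_x]$. At $x=0$ we may take $t=1$, and the value of $\overline\xi$ is $1$.

For a continuous character $\eta$ of $G_1$ with values in a complete field of characteristic $p$ containing $\bF_q$, and for $j\geq1$, put
\[
\mathcal L(j,\eta;X)=\prod_{x\neq0}\big(1-\psi_x^j\,\eta(\alpha_x)X^{\deg x}\big)^{-1}.
\]
Apply \eqref{eq:trace} over the finite quotients of $\bF_q\llbracket G_1\rrbracket$, with $\Theta=(-u)^j\overline\xi$ and with $\Theta=\overline\xi$. We obtain three facts.
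\begin{enumerate}
\item[(i)] The series $\mathcal L(j,\eta;X)$ converges for $|X|\leq1$, since the coefficients of the universal series tend to zero.
\item[(ii)] If $q-1$ divides $j$, then $\mathcal L(j,\eta;1)=0$. Indeed, the series is $1-X$ times the determinant for $\Theta=\overline\xi$, which also converges for $|X|\leq1$.
\item[(iii)] Let $\overline D\in\bF_q\llbracket G_1\rrbracket\llbracket X\rrbracket$ be the reduction of $D$ on the component of $\kappa_k$. By Lemma \ref{lem:cartier}, its specialization at $\eta$ is $\overline D_\eta=\prod_l\mathcal L(q-l,\eta;X)$.
\end{enumerate}

We also need an algebraic description of $\alpha_x$. On the Anderson motive, with basis $(1,\tau)$, the operator $\tau$ has the matrix $\varpi\,\Theta(x,\varpi)^{-1}$, where
\[
\Theta(u,z)=\begin{pmatrix}1&z\\u&0\end{pmatrix}.
\]
The element $\beta_x$ is a root of the characteristic polynomial of $\tau^m$ on the motive. So $\alpha_x$ is an eigenvalue of $\Theta(\cdot,\varpi)_x$. Comparing determinants, the eigenvalues of $\Theta(\cdot,z)_x$ are
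\begin{equation}\label{eq:eigen}
\alpha_x(z)\qquad\text{and}\qquad\psi_xz^m\alpha_x(z)^{-1},
\end{equation}
where $g(z)$ denotes the series $g\in G_1$ with $\varpi$ replaced by $z$.

\subsection{Optimality}
Fix $\delta\in(0,1)$ with $\log_q\delta$ irrational. Let $L_0=\overline\bF_q((z))$ with $|z|=\delta$. Let $L$ be the completion of $L_0(\varpi)$ for the Gauss norm with $|\varpi|=q^{-1}$. It is a complete extension of $K$.

\begin{thm}\label{thm:optimal}
Let $k\equiv4\bmod q-1$. Let $z_1,\dots,z_N\in L_0$, with $N\geq1$, be algebraically independent over $\bF_q$ and of absolute value $\delta$. Put $\eta(g)=\prod_jg(z_j)$ and $\kappa=\kappa_k\eta$. Then $\delta(\kappa)=\delta$, and $D_\kappa$ has radius of convergence exactly $\delta^{-1}$. Such weights come arbitrarily close to $\kappa_k$ in the supremum norm.
\end{thm}
\begin{proof}
We have $\delta(\kappa)\leq\|\eta\|\leq\delta$. By Theorem \ref{thm:series}, the first two claims follow if $D_\kappa$ does not converge on the closed disc $|X|\leq\delta^{-1}$.

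Each coefficient of $D_\kappa$ has the form $\sum_{i\geq0}c_i\varpi^i$ with $c_i\in L_0$, where $c_0$ is the corresponding coefficient of $\overline D_\eta$. The nonzero terms of this sum have distinct absolute values, so the sum has absolute value at least $|c_0|$. It is therefore enough to show that $\overline D_\eta$ does not converge on this disc.

Consider the matrix
\[
\Psi=\bigoplus_l(-u)^{q-l}\,\Theta(u,z_1)\otimes\cdots\otimes\Theta(u,z_N),
\]
and put $\mathcal G(X)=\det(1-X\,\mathcal C\circ\Psi)$. This is a polynomial $1+\sum_{n\geq1}\mathcal G_nX^n$ with $\mathcal G_n\in\bF_q[z_1,\dots,z_N]$. After conjugation by $\operatorname{diag}(1,z_1^{1/2})$, the entries of $\Theta(u,z_1)$ have degree at most $1/2$ in $z_1$. So $\mathcal G_n$ has degree at most $n/2$ in $z_1$. Thus $\mathcal G(1/z_1)$ is $1$ plus terms of negative degree in $z_1$. By algebraic independence,
\begin{equation}\label{eq:nonzero}
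\mathcal G(1/z_1)\neq0.
\end{equation}

For $J\subset\{1,\dots,N\}$, put
\[
z_J=\prod_{j\in J}z_j,\qquad\eta_J(g)=\prod_{j\notin J}g(z_j)\prod_{j\in J}g(z_j)^{-1}.
\]
By \eqref{eq:trace}, \eqref{eq:eigen} and (iii), we have an identity in $L_0\llbracket X\rrbracket$:
\[
\mathcal G(X)=\overline D_\eta(X)\ \prod_l\prod_{J\neq\emptyset}\mathcal L\big(q-l+|J|,\eta_J;z_JX\big).
\]
By (i), every factor with $J\neq\emptyset$ converges for $|X|\leq\delta^{-1}$. Since $k\equiv4$, one of the indices $l$ is congruent to $2$ modulo $q-1$. By (ii), the factor with this $l$ and $J=\{1\}$ vanishes at $X=1/z_1$. If $\overline D_\eta$ converged on the closed disc, we would get $\mathcal G(1/z_1)=0$. This contradicts \eqref{eq:nonzero}.

For the last claim, take $N$ prime to $p$, and let $\zeta\in\overline\bF_q$ be a primitive $N$-th root of unity. The field $L_0$ has infinite transcendence degree. So for $0<\varepsilon<\delta$, we can choose algebraically independent $z_j$ with $|z_j-\zeta^jz|<\varepsilon$. For $g\in G_1$, the product $\prod_jg(\zeta^jz)$ is a series in $z^N$ with constant term $1$. Hence $|\eta(g)-1|\leq\max(\varepsilon,\delta^N)$ for all $g$, and this is as small as we like.
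\end{proof}

\end{document}
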